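# Partial and generic regularity of the free boundary in the porous medium equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the moving free boundary of an arbitrary nonnegative solution of $u_t=\Delta u^m$, $m>1$, in dimension $N\ge2$. It is the graph of a semiconcave function, and it is smooth away from the critical points of that function. The singular set has Hausdorff dimension at most $N-1$. Outside a set of dimension at most $N-2$, every singularity is, to infinite order, a collision of two smooth fronts. Both bounds are sharp. The singular times have dimension $0$ in the plane and at most $1/2$ in $\mathbb R^3$, so in these dimensions the moving free boundary is smooth at almost every time. No flatness, monotonicity, convexity or nondegeneracy is assumed.

## 1. Introduction

Let $u\ge0$ solve $u_t=\Delta u^m$, with $m>1$ and $N\ge2$. Put
$$a=m-1,\qquad U=u^m,\qquad v=\tfrac ma u^a .$$
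Mass moves with velocity $-\nabla v$, where $v$ is the pressure.

Huang and Liu [HL] determined the exponents $p$ for which this flow contracts the Wasserstein distance $W_p$. That problem arose from Vázquez's counterexample for large $p$ [V1]. The counterexample rests on *focusing*: when a hole in the support closes, the velocity can become unbounded [AG]. We address the underlying question. Where, and how often, is a porous medium flow singular?

### Previous results

- Caffarelli and Friedman [CF] proved that the moving free boundary is a Hölder graph.
- For compactly supported nondegenerate data and large times, it is Lipschitz [CVW], $C^{1,\alpha}$ [CW] and smooth [K].
- It is smooth for short times for regular nondegenerate data [DH], and for all times under a concavity condition [DHL].
- Kienzler, Koch and Vázquez [KKV] proved that flatness implies smoothness, and removed nondegeneracy from the large-time theorem.
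- Liu, Wang and Zhou [LWZ] recently proved smoothness outside the initial support wherever the solution is monotone in a cone of directions, as conjectured in [KKV].

These smoothness results give conditions that exclude singularities. For general data singularities do occur, and they need not be radial [AA]. I know of no previous bound on the dimension of the singular set or of the set of singular times.

### The new result

A *solution* is a continuous nonnegative distributional solution. Let $\Omega\subset\mathbb R^N$ be open, and let $u$ be a solution in $\Omega\times[0,t_*)$ with $u(\cdot,0)=0$. No boundary condition is imposed. This includes the Cauchy problem with any bounded integrable datum $u_0\ge0$, on taking $\Omega=\mathbb R^N\setminus\operatorname{supp}u_0$.

Define the arrival time and the free boundary by
$$T(x)=\inf\{t:u(x,t)>0\},\qquad \Gamma=\partial\{u>0\}\cap(\Omega\times(0,t_*)),$$
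and let $\Omega_*=\{T<t_*\}$. A point of $\Gamma$ is *regular* if, near it, $\Gamma$ is a $C^\infty$ hypersurface and $v$ is $C^\infty$ up to $\Gamma$ with $\nabla v\ne0$. Let $S$ be the set of $x\in\Omega_*$ for which $(x,T(x))$ is not regular. Thus $T(S)$ is the set of singular times.

Write $O(r^\infty)$ for a quantity that is $O(r^k)$ for every $k$. We call $x_0$ a *collision point* if, as $r\to0$,
$$\frac{T(x_0+rx)-T(x_0)}r=\min\{f_r^+(x),f_r^-(x)\}+O(r^\infty)\quad\text{uniformly in }B_1,\tag{1.1}$$
where $f_r^\pm\to\mp c_\pm\,\nu\cdot x$ in $C^\infty(\overline B_1)$, for some unit vector $\nu$ and some $c_\pm>0$.

**Theorem 1.** Let $\dim$ denote Hausdorff dimension.

- **(a)** $T$ is locally Lipschitz and locally semiconcave in $\Omega_*$, and $\Gamma$ is its graph.
- **(b)** $S=\{x\in\Omega_*:0\in\partial T(x)\}$, where $\partial T$ is the superdifferential.
- **(c)** $\dim S\le N-1$.
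- **(d)** $S=S_0\cup S_1$, where $\dim S_0\le N-2$, every point of $S_1$ is a collision point, and $\dim T(S_1)=0$.
- **(e)** $\dim T(S)\le (N-2)/2$. In particular, for $N=2,3$, almost every time is free of singular points. For $N\ge4$, $\dim(S\cap\{T=t\})\le N-4$ for almost every $t$.

Two colliding planar fronts show that (c) is sharp. The two-dimensional focusing solution of [AG], extended trivially in $N-2$ variables, shows that $N-2$ in (d) is sharp.

**Corollary 2.** Let $N\in\{2,3\}$, and let $u_0$ be any bounded, compactly supported probability density. Let $t_w<\infty$ be the time after which $u>0$ on $\operatorname{supp}u_0$. There is a relatively closed set $E\subset(t_w,\infty)$ with $\dim E\le(N-2)/2$ and the following property. Near every time in $(t_w,\infty)\setminus E$, the whole free boundary is smooth, the pressure is smooth up to it, and $t\mapsto u(t)$ is Lipschitz in $W_\infty$.

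We make no claim about boundary points that are still waiting on $\operatorname{supp}u_0$. Smoothness at almost every time remains open for $N\ge4$.

### Method and tools

Theorem 1 is the porous medium counterpart of the theorems of Caffarelli [C] and of Figalli, Ros-Oton and Serra [FRS] on the Stefan problem. From that theory we borrow integration in time, the use of semiconvexity, and the Sard-type strategy. See also [EKM] for singular points as critical points of an arrival time.

We use no monotonicity formula and no classification of focusing profiles. The main tool is a localization estimate for
$$L=\partial_t-mu^{m-1}\Delta .$$
This is the forward version of the adjoint operator in [HL].

We use four known results.

**(F1)** [V2, DK]. Solutions are smooth where positive, and positivity at an interior point persists in time. The Dirichlet problem in a ball with continuous nonnegative data is solvable and obeys the comparison principle. A solution in $\mathbb R^N\times[t_1,t_2)$ is determined by its values at time $t_1$.

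**(F2)** [DF, V2]. There is $\alpha=\alpha(m,N)\in(0,1)$ such that, for a bounded solution in $B_1\times(-1,0]$, the $C^\alpha$ norms of $u$ and $v$ in $B_{1/2}\times[-\frac12,0]$ are bounded in terms of $\sup u$.

**(F3)** [KKV, Theorem 1]. Suppose $(x_N+t-\delta)_+\le v\le(x_N+t+\delta)_+$ in $B_1\times(-1,0]$, with $\delta\le\delta_0(m,N)$. Then in $B_{1/2}\times(-\frac12,0]$ the free boundary is smooth, $v$ is smooth up to it, and each derivative of $v-(x_N+t)$ is $O(\delta)$ in $\{v>0\}$. By scaling and covering, this applies on compact sets to every travelling wave
$$V_p(x,t)=|p|^{-2}(t-p\cdot x)_+,\qquad p\neq0 .$$

**(F4)** [Y]. If $\varphi$ has $C^k$ norm at most $1$ on the unit ball of $\mathbb R^n$, with $k\geq 2$, and $0<\varepsilon<1$, then $\varphi(\{|\nabla\varphi|\le\varepsilon\})$ is covered by $C(n,k)\varepsilon^{-n/k}$ intervals of length $\varepsilon$.

A point is *wet* if $u>0$ there and *dry* otherwise. By (F1), the wet set is $\{t>T(x)\}$.

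## 2. A localization estimate

Write $A=mu^a=av$, so that $L=\partial_t-A\Delta$. In the wet set, $LU=0$.

**Lemma 3.** Let $u$ be a solution in $\overline B_R\times[t_1,t_1+s]$ with $v\le M$. Put
$$\tau=sM/R^2,\qquad Y=(v/M)^{m/a}.$$
Let $z$ be continuous on the cylinder, with $z\le0$ at dry points and at time $t_1$. In the wet set, assume that $Lz\le0$ classically and that $z\le ZY^{-q}$, where $Z>0$ and $q\ge0$. Then
$$z\le CZe^{C\tau-c/\tau}\,Y\quad\text{in }B_{R/2}\times[t_1,t_1+s],$$
where $c,C>0$ depend only on $m,N,q$.

*Proof.* By scaling, take $R=M=Z=1$ and $t_1=0$. Let $\theta=a/(2m)$ and $F=2Y-Y^{1+\theta}$. Then $Y^\theta=v^{1/2}$, $Y\le F\le2Y$ and $|\nabla F|\le2|\nabla Y|$. Since $LY=0$,
$$LF=\theta(1+\theta)AY^{\theta-1}|\nabla Y|^2 .$$
For $\Psi=Fe^\phi$, this term absorbs the cross term $-2A\nabla F\cdot\nabla\phi$ by Young's inequality. In the wet set we obtain
$$L\Psi\ge\Psi\big[\phi_t-C_0v^{1/2}(|\nabla\phi|^2+|\Delta\phi|)\big].\tag{2.1}$$
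Let $\zeta=1-|x|^2$ and $K=2(1+q)/\theta$. For $\lambda>0$ take
$$\phi=-K\log\zeta+\lambda(|x|^2-\tfrac12)+C_1(1+\lambda^2)t .$$
Then $|\nabla\phi|^2+|\Delta\phi|\le C(1+\lambda^2)\zeta^{-2}$.

Any point with $z>\Psi$ is wet and satisfies $v^{1/2}\le4\zeta^2$. This is clear if $|x|^2\le\frac12$. Otherwise $Y\zeta^{-K}\le\Psi<Y^{-q}$, which gives $Y^\theta\le\zeta^2$. For $C_1$ large, (2.1) therefore gives $L\Psi>0$ at every such point.

Suppose $\sup(z-\Psi)>0$. Every limit of a maximizing sequence has $z>0$, so it is wet and has $t>0$. It also has $|x|<1$, because $\Psi\to\infty$ at wet points of the lateral boundary. At this maximum $L(z-\Psi)\ge0$, a contradiction.

Hence $z\le\Psi$. In $B_{1/2}$ we have $\phi\le C-\lambda/4+C_1(1+\lambda^2)\tau$. Choose $\lambda=1/(8C_1\tau)$. ∎

**Corollary 4.** There is $\tau_0(m,N)>0$ with the following property. If, in the cylinder of Lemma 3, $\tau\le\tau_0$ and $v(\cdot,t_1)\le M_1$, then $v\le2M_1$ in $B_{R/2}\times[t_1,t_1+s]$. The value $M_1=0$ is allowed.

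*Proof.* For $z=Y-(M_1/M)^{m/a}$, Lemma 3 gives $z\le Y/2$. ∎

## 3. Semiconcavity of the arrival time

Extend $u$ by zero to $t<0$ and set $w=\int_{-\infty}^tU\,dt$. Then
$$\Delta w=u,\qquad w_t=U=(\Delta w)^m,\qquad \{w>0\}=\{u>0\}.\tag{3.1}$$
By (F2) and elliptic regularity, $w$ is $C^1$ in $(x,t)$ and $C^2$ in $x$, with $D_x^2w$ locally bounded. It is smooth in the wet set, where
$$L\partial_ew=0,\qquad Lw=-aU .$$
At dry points $\nabla w=0$. Also $D_x^2w=0$ there, since it is nonnegative with trace zero.

If $(\tilde u,\tilde w)$ is another pair satisfying (3.1), convexity of $s\mapsto s^m$ gives
$$L(w-\tilde w)=u^m-\tilde u^m-mu^a(u-\tilde u)\le0.\tag{3.2}$$

**Proposition 5.** On each compact subset of $\Omega\times[0,t_*)$ there is $\Lambda$ such that, for $X=(x,t)$ and all small $\xi\in\mathbb R^{N+1}$,
$$|\nabla w|\le\Lambda U,\qquad 2w(X)-w(X+\xi)-w(X-\xi)\le\Lambda|\xi|^2U(X).\tag{3.3}$$

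*Proof.* Work in cylinders $\overline B_R\times[0,t_2]$ with $\overline B_R\subset\Omega$ and $t_2<t_*$. The first estimate is Lemma 3 with $z=\partial_ew$.

For the second, let $z$ be its left side. Then $Lz\le0$ by (3.2), and $z\le0$ at dry points, including $t=0$. To apply Lemma 3, we need $z\le C|\xi|^2U^{-q}$ at wet points, with $C,q$ independent of $\xi$.

By (F2), $v$ is comparable to $v(X)$ in the space-time ball of radius $cv(X)^{1/\alpha}$ about $X$. After rescaling, the equation is uniformly parabolic there. Interior estimates bound $D_{x,t}U$, and hence $D^2_{x,t}w$, by $CU(X)^{-q_1}$ in a ball of radius $cU(X)^{q_1}$, for some fixed $q_1$. This gives the required bound when $|\xi|\le cU(X)^{q_1}$. For larger $\xi$, use $z\le C\le C'|\xi|^2U(X)^{-2q_1}$. ∎

**Proof of Theorem 1(a).** In the wet set, (3.3) gives $D^2_{x,t}w\ge-\Lambda UI$. For $\ell>0$, the level set $\{w=\ell\}$ is a smooth graph $t=T_\ell(x)$ with gradient
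$$P=-\nabla w/U,\qquad |P|\le\Lambda .$$
For a unit vector $e$ and $\xi=(e,P\cdot e)$,
$$\partial_{ee}T_\ell=-D^2w[\xi,\xi]/U\le\Lambda(1+\Lambda^2).$$
Thus, for each $t_2<t_*$, the functions $\min(T_\ell,t_2)$ are locally Lipschitz and semiconcave in $\Omega$, uniformly in $\ell$. Here $T_\ell=\infty$ where the level is not reached. As $\ell\downarrow0$ they decrease to $\min(T,t_2)$. Finally, $T>0$ by Corollary 4. ∎

From now on we work in a small ball in $\Omega_*$ on which $\sup T<t_2$, and at times $t<t_2$. Countably many such balls cover $\Omega_*$. Enlarge $\Lambda$ so that $T-\Lambda|x|^2$ and $\min(T_\ell,t_2)-\Lambda|x|^2$ are concave. Since $T\le T_\ell$,
$$T(y)\le t+P(x,t)\cdot(y-x)+\Lambda|y-x|^2\quad\text{for every wet }(x,t).\tag{3.4}$$

**Lemma 6.** For small $r$,
$$|D_x^2w|\le Cu,\tag{3.5}$$
$$v(x,t)\le C\frac{|x-y|^2}{T(y)-t}\quad\text{if }t<T(y),\tag{3.6}$$
$$\sup\{v(y,t):y\in B_r(x),\ t\le T(x)+r\}\ge cr,\tag{3.7}$$
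$$\operatorname{osc}_{B_r(x)}T\ge cr^{2-\alpha}.\tag{3.8}$$

*Proof.* The eigenvalues of $D_x^2w$ are at least $-\Lambda U$ and sum to $u$. This gives (3.5).

Apply Cauchy–Schwarz to the nonnegative matrix $D^2_{x,t}w+\Lambda UI$. It gives $|\nabla U|^2\le Cu(U_t+\Lambda U)$, and so $|\nabla v|^2\le C(v_t+\Lambda v)$. Along a line with spatial velocity $b$, it follows that $dv/dt\ge-\Lambda v-C|b|^2$ while $v>0$. Integrate from $(x,t)$ towards the dry point $(y,T(y))$, stopping at the first zero of $v$. This gives (3.6).

The ball $B_r(x)$ is dry at time $T(x)-\Lambda r$, and its centre is wet after time $T(x)$. Corollary 4 with $M_1=0$ gives (3.7).

The same ball is dry at time $T(x)-\operatorname{osc}_{B_r(x)}T$. By (F2), $v\le Cr^\alpha$ on it until time $T(x)+r$. Corollary 4 now gives (3.8). ∎

## 4. Noncritical points are regular

### Blow-ups

Translate a point of $\Gamma$ to $(0,0)$ and define
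$$v_r=\frac{v(rx,rt)}r,\qquad w_r=\frac{w(rx,rt)}{r^{2+1/a}},\qquad T_r=\frac{T(rx)}r .$$
This scaling preserves (3.1) and (3.7). By semiconcavity, $T_r$ converges locally uniformly to
$$h(x)=\min_{p\in\partial T(0)}p\cdot x,\qquad\text{and}\qquad T_r(x)\le h(x)+\Lambda r|x|^2.\tag{4.1}$$

Suppose the $v_r$ are locally uniformly bounded, on $\mathbb R^{N+1}$ or on $\{t\le0\}$. By (F2), subsequences converge locally uniformly there to a pair satisfying (3.1). The limit $w$ is convex in $(x,t)$, because the constant in the second inequality of (3.3) becomes $\Lambda r$.

The wet set of the limit is exactly $\{t>h(x)\}$. Indeed, the limit vanishes on $\{t\le h\}$. By (3.7), interior points of its domain on the graph of $h$ are limits of wet points. The inequality $|\nabla w|\le\Lambda w_t$ then makes every point above the graph wet.

**Lemma 7.** Let $(u,w)$ satisfy (3.1) in $\mathbb R^N\times(-\infty,0)$, with $u$ a solution and $w\ge0$ convex. Suppose the wet set is $\{t>h(x)\}$, where $h$ is finite, concave and positively $1$-homogeneous, and $h(e)>0$ for some $e$. Then $v=V_p$ for some $p\ne0$.

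*Proof.* Since $h(x-se)\le h(x)-sh(e)$ for $s>0$, every time slice of the wet set is connected.

Fix $y$ with $h(y)<0$ and put $\xi=(y,h(y))$. The convex function $w$ vanishes on the ray $\mathbb R_+\xi$, so $z=-\partial_\xi w\ge0$. Also $Lz=0$ in the wet set. We claim that $z\equiv0$.

If not, the strong maximum principle gives $t'<0$ such that $z>0$ at all wet points with $t>t'$. Choose $X_1$ on the ray and a space-time ball $\mathcal B$ about $X_1$, of radius $r$, with closure in $\{t'<t<0\}$. Put
$$\zeta=r^2-|X-X_1|^2,\qquad \theta=a/m,\qquad G=U+U^{1+\theta}.$$
We have $LG=-\theta(1+\theta)AU^{\theta-1}|\nabla U|^2$ and $A=mU^\theta$. Young's inequality gives $L(\zeta^2G)\le CU$. Since $Lw=-aU$, there is $C_2$ such that
$$\Phi=\zeta^2G+C_2(w-\delta U)$$
satisfies $L\Phi\le0$ for every $\delta$. Fix $0<\delta<r^4/(2C_2)$.

In $\mathcal N=\mathcal B\cap\{0<t-h(x)<\delta\}$, convexity in $t$ gives $w\le\delta U$. Thus $\Phi\le0$ on $\partial\mathcal N$, except where $t-h=\delta$. On that compact part, $z$ has a positive minimum. The maximum principle gives $z\ge c\Phi$ in $\mathcal N$, and hence $z\ge c'U$ near $X_1$.

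So $w$ is nonincreasing in the direction $\xi+(0,c')$ near $X_1$. But $w(X_1)=0$, and this direction leads from $X_1$ into $\{t>h\}$. This contradiction proves the claim.

The span of the vectors $\xi$ projects onto $\mathbb R^N$. It does not contain the time direction, since $w_t\not\equiv0$. It is therefore a hyperplane $\{t=p\cdot x\}$, and $h=p\cdot x$ on $\{h<0\}$.

Thus $w$ is a function of $\sigma=t-p\cdot x$, positive exactly for $\sigma>0$. There (3.1) gives $u=|p|^2U'=|p|^2uv'$. Hence $v=V_p$. ∎

**Proof of Theorem 1(b).** At a regular point $v_t=|\nabla v|^2>0$, so $T$ is smooth with $\nabla T\ne0$.

Conversely, suppose $0\notin\partial T(0)$. Then $h(e)>0$ for some $e$, and $T(re)\ge cr$ for small $r$. Taking $y=(2r/c)e$ in (3.6) gives $v\le Cr$ in $B_r\times\{t\le r\}$.

Hence a subsequence of $v_r$ converges on $\mathbb R^{N+1}$. The limit equals $V_p$ for $t<0$ by Lemma 7, and for all $t$ by (F1). In particular $h=p\cdot x$.

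Convergence of both $v_r$ and $T_r$ gives
$$V_p(x,t-\delta)\le v_r\le V_p(x,t+\delta)$$
on any fixed compact set, with $\delta\to0$. By (F3), the origin is regular. ∎

As a consequence,
$$T(y)\le T(x)+\Lambda|y-x|^2\quad\text{for }x\in S.\tag{4.2}$$
In particular $|T(x)-T(y)|\le\Lambda|x-y|^2$ for $x,y\in S$.

## 5. Geometry of the singular set

Fix $\kappa=\alpha/10$. Call $\rho$ a *flat scale* at $x\in S$ if there is a hyperplane $H$ such that
$$\operatorname{dist}(x,H)\le\rho^{1+\kappa},\qquad T\ge T(x)-\rho^{2-2\kappa}\quad\text{on }H\cap B_\rho(x).$$

**Lemma 8.** Let $B$ be a closed ball of small radius $r$, and let $\rho=r^{1+\kappa}$. Then $S\cap B$ is covered by $C(r/\rho)^{N-1}$ balls of radius $\rho$. The points of $S\cap B$ at which $\rho$ is not a flat scale are covered by $C(r/\rho)^{N-2}$ such balls.

*Proof.* Let $K$ be the convex hull of $S\cap B$. By (4.2) and semiconcavity, $\operatorname{osc}_KT\le Cr^2$. By (3.8), the inradius of $K$ is at most $Cr^{2/(2-\alpha)}$.

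The width of a convex set is at most a dimensional constant times its inradius. So $K$ lies within distance $Cr^{1+\alpha/2}=o(\rho^{1+\kappa})$ of a hyperplane $H_0$. This proves the first assertion.

Let $K'$ be the projection of $K$ onto $H_0$, and let $\partial K'$ be its boundary in $H_0$. Suppose $x\in S\cap B$ has projection $x'$ at distance more than $2N\rho$ from $\partial K'$. Then $K'$ contains a regular $(N-1)$-simplex with centre $x'$ and inradius $2\rho$.

Lift the vertices of this simplex to points of $K$, and let $H$ be the hyperplane through them. Then $H\cap B_\rho(x)\subset K$ and $\operatorname{dist}(x,H)\le\rho^{1+\kappa}$. Since $Cr^2\le\rho^{2-2\kappa}$, the scale $\rho$ is flat at $x$.

The remaining points lie within $C\rho$ of $\partial K'$. As the boundary of a convex set of diameter at most $2r$ in $\mathbb R^{N-1}$, this set is covered by $C(r/\rho)^{N-2}$ balls of radius $\rho$. ∎

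**Proof of Theorem 1(c).** Iterate the first assertion along $r_n=r^{(1+\kappa)^n}$. This covers $S\cap B$ by $C^nr_n^{-(N-1)}$ balls of radius $r_n$. The factor $C^n$ is bounded by a power of $|\log r_n|$. ∎

Let $S_1$ consist of those $x\in S$ for which there is $J\ge1$ such that, for all small $d$, the interval $[d,d^{1/J}]$ contains a flat scale at $x$. Put $S_0=S\setminus S_1$.

**Lemma 9.** $\dim S_0\le N-2$.

*Proof.* Fix $\beta>0$, and choose $n$ with $\beta(1+\kappa)^n\ge3$. For $r=2^{-i}$, let $E_i$ be the set of points of $S$ at which none of $r_1,\dots,r_n$ is flat. Every point of $S_0$ lies in infinitely many $E_i$.

By Lemma 8, $E_i$ is covered by $C^{n+1}r^{-N}(r/r_n)^{N-2}$ balls of radius $r_n$. The sum of the $(N-2+\beta)$-th powers of these radii is at most
$$C^{n+1}r^{-2}r_n^\beta\le C^{n+1}2^{-i}.$$
This is summable in $i$, so $\mathcal H^{N-2+\beta}(S_0)=0$. ∎

## 6. Points of $S_1$ are collision points

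Fix a point of $S_1$, and translate so that it is $0$ and $T(0)=0$.

We will use the following splitting. Suppose a hyperplane is dry, inside some ball, up to a given time. Then $w$, $\nabla w$ and $D_x^2w$ vanish on it. The restrictions of $(u,w)$ to its two sides, extended by zero, therefore satisfy (3.1) separately. In particular, each side is a solution.

**Lemma 10.** There are $\gamma\in(0,\frac1{10})$ and $g,C>0$ such that, for all small $d$:

1. There is a hyperplane $H_d$ with $\operatorname{dist}(0,H_d)\le d^{1+\gamma}$ and $T\ge-gd^{1+\gamma}$ on $H_d\cap B_d$.
2. $v\le Cd$ in $B_d\times\{t\le gd^{1+\gamma/2}\}$.

Moreover, after a rotation, $h=\min(-c_+x_N,c_-x_N)$ with $c_\pm>0$.

*Proof.* Let $J$ be as in the definition of $S_1$, and choose a very small flat scale $\rho_0$. Set
$$\gamma=\kappa/J,\qquad \varepsilon=\gamma/10,\qquad g=\rho_0^{1-4\kappa}.$$
In Steps 1 and 2, constants do not depend on $\rho_0$.

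*Step 1: dry hyperplanes at every scale.* For $d\le\rho_0$ there is a flat scale $\rho$ with $d\le\rho\le\min(\rho_0,d^{1/J})$. Contract its hyperplane towards $0$ by the factor $d/\rho$, and call the result $H_d$.

Its distance from $0$ is at most $d\rho^\kappa\le d^{1+\gamma}$. On $H_d\cap B_d$, semiconcavity gives
$$T\ge-d\rho^{1-2\kappa}-\Lambda d\rho\ge-gd^{1+\gamma}.$$
This proves assertion 1.

*Step 2: induction on scales.* Define
$$(\sigma_d,M_d)=\begin{cases}(2gd,\ C_*d^\alpha),&\rho_0^{1+\varepsilon}<d\le\rho_0,\\ (gd^{1+\gamma/2},\ C_*d/g),&d\le\rho_0^{1+\varepsilon},\end{cases}$$
where $C_*\geq 1$ is a large constant. In the first range $g\le d^{1-5\kappa}$. Hence, in both ranges,
$$\sigma_dM_d\le2C_*d^{2+\gamma/2}.$$
Set $g_d=g$ in the first range, and recursively $g_{R^{1+\varepsilon}}=(1-R^{\varepsilon/2})g_R$. If $\rho_0$ is small, then $g_d\ge g/2$ for all $d$. We claim that
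$$\begin{aligned}|P|&\ge g_d&&\text{at wet points of }B_d\times\{t\le-\sigma_d\},\\ v&\le M_d&&\text{in }B_d\times\{t\le\sigma_d\}.\end{aligned}\tag{6.1}$$

In the first range these follow from (3.4) with $y=0$ and from (F2). Assume (6.1) at scale $R$, and let $d=R^{1+\varepsilon}$. On $\overline B_{2d}\times[-\sigma_R,\sigma_R]$, the parameter of Lemma 3 satisfies
$$\tau\le C_*R^{3\varepsilon}.\tag{6.2}$$

We first bound $v$. Fix $t\le-\sigma_R$. Since $\nabla w(0,t)=0$, (6.1) and (3.5) give
$$\tfrac g2\sup_{B_{2d}}U\le\sup_{B_{2d}}|\nabla w|\le Cd\sup_{B_{2d}}u .$$
So $v\le C'd/g$ in $B_{2d}$ at these times, with $C'$ independent of $C_*$. Take $C_*\ge2C'$. Corollary 4 and (6.2) give the second line of (6.1) at scale $d$.

We now bound $|P|$. Let $(x,t)$ be wet, with $x\in\overline B_{2d}$ and $t\le-\sigma_R$. Then $x\notin H_R$. Let $\nu$ be the unit normal to $H_R$ pointing to the side of $x$. Write $x=x'+b\nu$ with $x'\in H_R$ and $0<b\le3d$. Let $P'$ be the component of $P$ parallel to $H_R$.

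For $y\in H_R\cap B_R$ we have $T(y)\ge t$, so (3.4) gives
$$P\cdot(y-x)+\Lambda|y-x|^2\ge0 .$$
Take $y=x'$ and, if $P'\ne0$, $y=x'-\frac R2P'/|P'|$. We obtain
$$P\cdot\nu\le3\Lambda d,\qquad |P'|\le6R^\varepsilon|P|+2\Lambda R .$$
Since $|P|\ge g_R\ge g/2$ and $R\le gR^\varepsilon$, it follows that
$$-P\cdot\nu\ge g':=(1-CR^\varepsilon)g_R .$$

Thus $z=g'U-\partial_\nu w\le0$ on this side of $H_R$ at time $-\sigma_R$. Apply Lemma 3 to the solution on this side, in $\overline B_{2d}\times[-\sigma_R,-gR^{1+\gamma}]$, extending $z$ by zero. Since $g\ge R$ and $M_R\ge R$, we get
$$z\le C\exp(-cR^{-3\varepsilon})M_R^{-m/a}U\le gR^\varepsilon U\quad\text{in }B_d .$$
The same argument applies on the other side. Hence $|P|\ge g_d$ at wet points of $B_d$ up to time $-gR^{1+\gamma}$. Since $gR^{1+\gamma}\le\sigma_d$, this closes the induction. Fixing $\rho_0$ proves assertion 2.

*Step 3: both fronts are present.* We have $h\le0$. By assertion 1, $h$ vanishes on a hyperplane, which we take to be $\{x_N=0\}$. By concavity, $h=\min(-c_+x_N,c_-x_N)$ with $c_\pm\ge0$.

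Suppose $c_+=0$, and put $y=\frac d2e_N$. Then $T=o(d)$ in $B_{d/2}(y)$.

If some $x\in B_{d/4}(y)$ were wet at time $-\sigma_d$, then (3.4) and (6.1) would give
$$T\big(x-\tfrac d4P/|P|\big)\le-gd/8+\Lambda d^2,$$
which is impossible for small $d$. So $B_{d/4}(y)$ is dry at time $-\sigma_d$.

By assertion 2 and Corollary 4, $y$ is still dry at time $\sigma_d$. Thus $T(y)\ge gd^{1+\gamma/2}$, contradicting (4.2). Hence $c_+>0$, and likewise $c_->0$. ∎

We next let the two fronts pass through each other without interacting. We then show that the interaction changes the arrival time by less than any power of the scale.

**Proposition 11.** The origin is a collision point.

*Proof.* Constants may depend on the point, but not on $r$. Put
$$\lambda=r^{\gamma/15},\qquad \omega=\lambda^{10}.$$

*Step 1: two independent smooth fronts.* Since $c_\pm>0$, the normals to $H_{10r}$ tend to $\pm e_N$. Translate this hyperplane to pass through $0$, and apply a rotation tending to the identity. By Lemma 10 and the Lipschitz bound on $T$, for small $r$,
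$$T_r\ge-Cr^\gamma\ge-\omega\quad\text{on }\{x_N=0\}\cap B_5.$$
Thus $u_r=u_r^++u_r^-$ splits into two solutions in $B_5\times\{t\le-\omega\}$.

By Lemma 10, the $v_r$ are locally uniformly bounded on $\{t\le0\}$. Any limit $w$ is convex and vanishes on $\{x_N=0\}$. Its restrictions to the two sides, extended by zero, are therefore convex. Lemma 7 identifies their pressures as
$$V^\pm=c_\pm^{-2}(t\pm c_\pm x_N)_+ .$$
Together with $T_r\to h$, this gives $\delta=\delta(r)\to0$ such that
$$V^\pm(x,t-\delta)\le v_r^\pm\le V^\pm(x,t+\delta)\quad\text{in }\overline B_4\times\{t\le-\omega\}.$$

Continue $u_r^\pm$ separately past time $-\omega$ by solving the Dirichlet problem in $B_4$ with lateral pressure
$$\max\{v_r^\pm(x,-\omega),\,V^\pm(x,t-\delta)\}.$$
Call the resulting solutions $\tilde u^\pm$, with time integrals $\tilde w^\pm$ as in (3.1) and arrival times $\tilde T^\pm$. By comparison, they stay between the same travelling waves. By (F3),
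$$\tilde T^\pm\to\mp c_\pm x_N\quad\text{in }C^\infty(\overline B_2),\tag{6.3}$$
and $\tilde v^\pm$ is comparable to $(t-\tilde T^\pm)_+$ in $B_2\times\{t\le1\}$.

On $\{x_N=0\}$ we have $\tilde T^\pm\ge-\omega$. By (4.1), the points $\pm C\omega e_N$ are wet for $u_r$ before time $-\omega$. Hence $|\tilde T^\pm(0)|\le C\omega$.

On $\{x_N=0\}\cap B_2$, the function $\tilde T^\pm+\omega$ is nonnegative, has bounded second derivatives, and is $O(\omega)$ at $0$. Its gradient at $0$ is therefore $O(\sqrt\omega)$. Writing $\nabla'$ for the first $N-1$ derivatives, we obtain
$$|\nabla'\tilde T^\pm(x)|\le C(\lambda^5+|x|).\tag{6.4}$$

*Step 2: the interaction is negligible.* Put
$$\tilde T=\min(\tilde T^+,\tilde T^-),\qquad \tilde u=\tilde u^++\tilde u^-,\qquad \tilde w=\tilde w^++\tilde w^- .$$
Fix $x_1\in B_{\lambda^5}$ and let $t_1=\tilde T(x_1)$. By (6.3) and (6.4), $t_1\le C\omega$. Since $\omega=o(r^{\gamma/2})$, Lemma 10 gives $v_r\le C$ in $B_1\times\{t\le t_1\}$. Define
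$$b_j=\lambda^{4+j},\qquad s_j=\lambda^3b_j\qquad(j\ge0).$$

In $\overline B_{2b_j}(x_1)\times\{t\le t_1-s_j\}$, (6.3) and (6.4) show that $\tilde u^+$ vanishes below the horizontal hyperplane through $x_1$, and $\tilde u^-$ vanishes above it. So $(\tilde u,\tilde w)$ satisfies (3.1) in this cylinder.

We claim that for each fixed $j$, uniformly in $x_1$,
$$\begin{aligned}v_r&\le C_jb_j&&\text{in }B_{b_j}(x_1)\times\{t\le t_1\},\\ |w_r-\tilde w|+|v_r-\tilde v|&=O(r^\infty)&&\text{in }B_{b_j}(x_1)\times\{t\le t_1-s_j\}.\end{aligned}\tag{6.5}$$
In the second line it suffices to estimate $w_r-\tilde w$. Indeed, its time derivative $U_r-\tilde U$ is uniformly Hölder by (F2). Backward difference quotients then give $U_r-\tilde U=O(r^\infty)$.

Let $j=0$. The second line is exact, because $t_1-s_0\le-\omega$. Lemma 10 gives $v_r\le Cb_0$ in $B_{2b_0}(x_1)$ for $t\le0$. If $t_1>0$, Corollary 4 extends this bound in $B_{b_0}(x_1)$ to time $t_1$, since $\tau\le C\omega/b_0^2=C\lambda^2$.

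Assume (6.5) for $j$. Then, for $t\le t_1-s_j$,
$$v_r\le\tilde v+O(r^\infty)\le Cb_{j+1}\quad\text{in }B_{2b_{j+1}}(x_1).$$
In $\overline B_{2b_{j+1}}(x_1)\times[t_1-s_j,t_1]$, both pressures are at most $C_jb_j$. So
$$\tau\le C_js_jb_j/b_{j+1}^2=C_j\lambda .$$
Corollary 4 gives the first line of (6.5) for $j+1$.

Let $\delta_j=O(r^\infty)$ bound $|w_r-\tilde w|$ at level $j$. Stop the last cylinder at time $t_1-s_{j+1}$. By (3.2), Lemma 3 applies to $w_r-\tilde w-\delta_j$ with the solution $u_r$. It also applies to $\tilde w-w_r-\delta_j$ with the solution $\tilde u$. Hence, at level $j+1$,
$$|w_r-\tilde w|\le\delta_j+Ce^{-c_j/\lambda}=O(r^\infty).$$
This proves (6.5).

*Step 3: the arrival times agree.* Suppose $T_r(x_1)>t_1+\Lambda b_j$. Then $v_r=0$ in $B_{b_j}(x_1)\times\{t\le t_1\}$. But $\tilde v\ge cb_j$ at one of the points $(x_1\pm\frac12b_je_N,\,t_1-s_j)$. This contradicts (6.5).

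Suppose $T_r(x_1)<t_1-C'b_j$, with $C'$ large. Then $\tilde v=0$ in $B_{b_j}(x_1)\times\{t\le T_r(x_1)+b_j\}$. By (3.7), $\sup v_r\ge cb_j$ there. This again contradicts (6.5).

Since $j$ is arbitrary, $T_r=\tilde T+O(r^\infty)$ in $B_{\lambda^5}$. Put
$$\varrho=r\lambda^5=r^{1+\gamma/3},\qquad f_\varrho^\pm(x)=\lambda^{-5}\tilde T^\pm(\lambda^5x).$$
By (6.3) and $|\tilde T^\pm(0)|\le C\lambda^{10}$, these functions tend to $\mp c_\pm x_N$ in $C^\infty(\overline B_1)$. Undoing the rotation gives (1.1). ∎

## 7. Singular times

**Proof of Theorem 1(d).** By Lemma 9 and Proposition 11, it remains to show that $\dim T(S_1)=0$.

Fix $x_0\in S_1$, $\beta>0$ and a large integer $k$. Rescale about $x_0$ as in (1.1), with $\nu=e_N$. Let $f=\min(f_r^+,f_r^-)$ and $\delta=r^{2k}$. For small $r$ we have $|T_r-f|\le\delta$ in $B_1$.

Over $|x'|\le\frac34$, the set $\{f_r^+=f_r^-\}$ is a graph $x_N=\psi(x')$. Put $\varphi(x')=f(x',\psi(x'))$. Both $\psi$ and $\varphi$ tend to $0$ in $C^\infty$, and
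$$c|x_N-\psi(x')|\le\varphi(x')-f(x)\le C|x_N-\psi(x')| .$$

Let $x\in B_{1/2}$ be a rescaled singular point. By (4.2),
$$f(y)\le f(x)+2\delta+\Lambda r|y-x|^2\quad\text{for }y\in B_1 .$$
Taking $y=(x',\psi(x'))$ gives $|x_N-\psi(x')|\le C\delta$. Taking other points of the graph then gives
$$\varphi(y')\le\varphi(x')+C\delta+C|y'-x'|^2 .$$
It follows that
$$|\nabla\varphi(x')|\le C\sqrt\delta=Cr^k,\qquad |T_r(x)-\varphi(x')|\le C\delta .$$

Apply (F4) with an order of differentiability at least $2(N-1)/\beta$. The values $T_r(x)$ are covered by $Cr^{-k\beta/2}$ intervals of length $Cr^k$. Since $k$ is arbitrary, the Hausdorff content satisfies
$$\mathcal H^\beta_\infty\big(T(S\cap B_{r/2}(x_0))\big)\le r^{N+1}$$
for all $r$ below a threshold depending on $x_0$ and $\beta$.

Given $\eta>0$, Vitali's covering lemma provides disjoint balls $B_{r_i/10}(x_i)$, with $r_i\le\eta$ satisfying this estimate, such that the balls $B_{r_i/2}(x_i)$ cover $S_1$. Therefore
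$$\mathcal H_\infty^\beta(T(S_1))\le\sum_ir_i^{N+1}\le C\eta .$$
Since $\eta$ and $\beta$ are arbitrary, $\dim T(S_1)=0$. ∎

**Proof of Theorem 1(e).** By (4.2), $T$ maps a subset of $S$ of diameter $r$ into an interval of length $\Lambda r^2$. Hence $\dim T(S_0)\le(N-2)/2$. Together with (d), this bounds $\dim T(S)$.

Let $N\ge4$ and $\beta>0$. Cover $S_0$ by subsets of diameters $r_i$ with $\sum r_i^{N-2+\beta}$ arbitrarily small. Then
$$\int^*\mathcal H_\infty^{N-4+\beta}(S_0\cap\{T=t\})\,dt\le\Lambda\sum_ir_i^{N-2+\beta}.$$
So the integrand vanishes for almost every $t$. By (d), almost every level set of $T$ misses $S_1$. ∎

**Proof of Corollary 2.** The time $t_w$ is finite because the positivity set eventually covers every compact set [V2]. Let $E=T(S)\cap(t_w,\infty)$.

Over a compact time interval in $(t_w,\infty)$, the whole free boundary is a compact subset of $\Gamma$. Regularity is an open condition, so $E$ is relatively closed. Its dimension is bounded by Theorem 1(e).

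Near any time in $(t_w,\infty)\setminus E$, all free boundary points are regular, and $|\nabla v|\le C$. The continuity equation $u_t=\operatorname{div}(u\nabla v)$ then gives $W_p(u(t),u(t'))\le C|t-t'|$ for every finite $p$. Let $p\to\infty$. ∎
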